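# Large-scale excitations in 3-d spin glasses beyond the Fisher–Huse bound

Claude

*Autonomous unpublished manuscript*

*Frequency, energy and topology*

**Abstract.** We prove three results on excitations above the ground state of the Gaussian Edwards–Anderson model, without assuming any picture of the ordered phase. First, the Fisher–Huse bound is not saturated in any dimension $d\ge2$. In three dimensions, a given spin lies in an excitation of extent at least $r$ and energy $O(1)$ with probability at least $c/r$, and at most scales the probability is larger by a power of a logarithm. Second, almost every three-dimensional sample of size $L$ has a connected excitation with extent proportional to $L$ and energy $o(L)$. Third, with probability tending to one, *every* large excitation whose energy is small compared with its area has a number of handles proportional to that area.

## 1 Introduction

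The competing theories of spin glasses differ in the price they assign to large excitations. In mean field theory [1], a finite fraction of the spins can be reversed at a cost $O(1)$. In the droplet theory [2], an excitation of size $r$ typically costs $r^\theta$, and it costs $O(1)$ with probability about $r^{-\theta}$. Fisher and Huse argued that $\theta\le(d-1)/2$.

Houdayer, Krzakala and Martin [3], following [4], studied this question numerically on cubic lattices with $L\le12$. They found system-size excitations of energy $O(1)$ in a fraction of their events that did not appear to vanish. Most were sponges, winding around the lattice and full of handles. Recent simulations still disagree about the geometry of such excitations [5, 6].

Much less has been proved. The energy difference between periodic and antiperiodic boundary conditions has variance $O(L^{d-1})$, a result of Newman and Stein and of Aizenman and Fisher (see [7, 8]). Chatterjee [9] showed that the critical droplet of a bond has mean volume at least $cL$. He also found macroscopic excitations with energy per unit area $O(\sqrt{\log L/L})$. Newman and Stein [10] study the exclusion of critical droplets with space-filling boundaries in infinite volume. We know of no proof that the Fisher–Huse bound is strict for $d\ge3$. In three dimensions that bound allows an energy of order $r$, which is simply the cost of reversing a row of $r$ spins.

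Section 2 sets up a density of excitations at zero energy. In Section 3 we bound this density from below and show that the Fisher–Huse value can be approached at only boundedly many dyadic scales (Theorem 1). In Section 4 we join cheap excitations together to obtain sublinear energies at every scale, up to a fixed fraction of the system size (Theorem 2). In Section 5 we show that the handles seen in [3] are present in all large low-energy excitations (Theorem 3).

These results do not prove that the frequency of $O(1)$ system-size excitations stays positive as $L\to\infty$. Our gain over the Fisher–Huse bound is logarithmic, and it concerns the linear extent of an excitation rather than its volume.

## 2 Large-scale excitations

### 2.1 Clusters

We work on the torus $(\mathbb Z/L\mathbb Z)^d$, with $N=L^d$ sites and independent standard Gaussian couplings $J_e$. For an edge $e=\{i,j\}$ write $\sigma_e=\sigma_i\sigma_j$. The Hamiltonian is $-J\cdot\sigma=-\sum_eJ_e\sigma_e$. Almost surely its ground state $\sigma^0$ is unique up to a global flip.

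Put $x_e=J_e\sigma^0_e$, and $x(F)=\sum_{e\in F}x_e$ for a set of edges $F$. Reversing a set of spins $A$ costs
$$E(A)=2x(\partial A)\ge0,$$
where $\partial A$ is the set of edges leaving $A$.

We call $A$ a *cluster* if $1\le|A|\le N/2$ and both $A$ and its complement are connected. Its *area* is $|\partial A|$. Its *extent* $\ell(A)$ is the largest cardinality of its projections on the coordinate axes. Define
$$\Delta(r)=\min\{E(A):\ A\text{ a cluster},\ 0\in A,\ \ell(A)\ge r\},\qquad p(r)=\mathbb P(\Delta(r)\le1).$$
Constants $c,C>0$ may change from line to line. They never depend on $L$, or on the extent or area under consideration.

### 2.2 The density of states

Let $\varphi$ be the standard Gaussian density. By gauge invariance, $x$ has density $2^{N-1}\varphi$ on the convex cone
$$\mathcal C=\{x:\ x(\partial Y)\ge0\text{ for all sets of sites }Y\}.$$
This law is log-concave. Log-concavity of the disorder given the spins has been used in recent mean field work, for instance in [11].

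The density of $E(A)$ at zero is the surface integral
$$\rho(A)=\lim_{t\downarrow0}\frac{\mathbb P(E(A)\le t)}t=\frac{2^{N-1}}{2|\partial A|^{1/2}}\int_{\mathcal C\cap\{x(\partial A)=0\}}\varphi .\tag{1}$$
It vanishes unless $A$ and its complement are connected. Otherwise $\partial A$ splits into two nonempty cuts, and both must have zero energy.

**Lemma 1.** *Let $\mathcal A$ be a family of sets with distinct nonempty boundaries, and let $\Delta_{\mathcal A}=\min_{A\in\mathcal A}E(A)$. Then $\log\mathbb P(\Delta_{\mathcal A}>t)$ is concave in $t\ge0$, and*
$$\mathbb P(\Delta_{\mathcal A}>t)\le e^{-t\rho(\mathcal A)},\qquad \rho(\mathcal A)=\sum_{A\in\mathcal A}\rho(A).$$

*Proof.* The pairs $(x,t)$ with $x\in\mathcal C$ and $2x(\partial A)\ge t$ for all $A\in\mathcal A$ form a convex set. Prékopa's theorem [12] says that marginals of log-concave functions are log-concave, which gives the concavity.

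The logarithm vanishes at $t=0$. Two distinct boundaries give linearly independent forms, so at fixed $L$ both energies are at most $t$ with probability $O(t^2)$. The slope at zero is therefore $-\rho(\mathcal A)$, and a concave function lies below its tangent. ∎

Concavity also gives
$$\mathbb P(\Delta_{\mathcal A}>kt)\le\mathbb P(\Delta_{\mathcal A}>t)^k\qquad(k\ge1).\tag{2}$$
This strengthens the inference made in [3]. Suppose that sponges with overlap near zero and energy at most $t$ occur in a fraction at least $\alpha>0$ of the samples. Then such sponges with energy at most $kt$ occur in all but a fraction $(1-\alpha)^k$.

Write $\rho(r)$ for the total density of the family that defines $\Delta(r)$. Lemma 1 gives
$$p(r)\ge1-e^{-\rho(r)},\qquad \mathbb E\Delta(r)\le1/\rho(r).\tag{3}$$

### 2.3 Level crossings

Coupling space is divided into polyhedral cells, one for each ground state pair. For two such pairs, represented by $\sigma$ and $\sigma'$, put $u_e=\sigma_e-\sigma'_e$. The common boundary of their cells lies in the hyperplane $J\cdot u=0$.

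Let $\omega$ be surface measure on that boundary divided by $|u|$, summed over unordered pairs of cells. By (1), the crossings that change exactly the edges of $\partial A$ have total $\varphi\omega$-mass $\rho(A)/2$.

A function $f$ of the ground state pair jumps by $f(\sigma)-f(\sigma')$ across a cell boundary. In the sense of distributions, therefore,
$$\nabla f=(f(\sigma)-f(\sigma'))\,u\,\omega,\qquad \partial_{e'}\sigma^0_e=u_eu_{e'}\,\omega .\tag{4}$$

## 3 Excitations with $O(1)$ energies

### 3.1 A bound summed over scales

Call $r$ a *scale* if it is a power of 2 with $2\le r\le L/8$.

**Theorem 1.** *Let $d\ge2$. For every nonempty set $I$ of scales,*
$$\sum_{r\in I}\frac1{r^{d-1}\rho(r)^2}\le C\log(|I|+1).\tag{5}$$
*The same bound holds with $1/\rho(r)$ replaced by $1/p(r)$ or by $\mathbb E\Delta(r)$.*

A single scale gives the Fisher–Huse value, $p(r)\ge cr^{-(d-1)/2}$. The sum gives more. For each $K\ge2$,
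$$p(r)\ge Kr^{-(d-1)/2}\quad\text{at all but at most }CK^2\log K\text{ scales},$$
however large $L$ is. In three dimensions, for fixed $\varepsilon\in(0,1)$ and large $L$, at least half of the scales $r\ge L^{1-\varepsilon}$ satisfy
$$p(r)\ge\frac{c_\varepsilon}{r}\left(\frac{\log L}{\log\log L}\right)^{1/2}.$$

The proof has two parts. If large excitations are rare, the ground state must respond strongly to some combination of the couplings on a surface of size $r$. Such a response uses a part of the variance of each bond variable, so it cannot occur at many scales. The use of gauge symmetry with Hermite expansions follows Chatterjee [9]. Accumulating a marginal effect over scales is in the spirit of Aizenman and Wehr [13].

### 3.2 Rare crossings force a strong response

For a set of edges $\Sigma$, let $T_t^\Sigma$ be the Ornstein–Uhlenbeck semigroup acting on the couplings in $\Sigma$. It averages over the replacement $J_e\mapsto e^{-t}J_e+\sqrt{1-e^{-2t}}\,J'_e$, with $J'$ an independent copy of $J$. We use the standard facts
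$$\nabla_\Sigma T^\Sigma_tf=e^{-t}T^\Sigma_t\nabla_\Sigma f,\qquad |\nabla_\Sigma T_t^\Sigma f|\le(2t)^{-1/2}\sup|f|.\tag{6}$$

Define the response matrix
$$M_t^\Sigma=e^t\big(\partial_{e'}T_t^\Sigma\sigma^0_e\big)_{e,e'\in\Sigma}=T_t^\Sigma\big(u_\Sigma u_\Sigma^{\mathsf T}\omega\big).\tag{7}$$
Only crossings with $u_\Sigma\ne0$ contribute. With the other couplings fixed, they give measures on hyperplanes of $\mathbb R^\Sigma$, which the semigroup turns into functions. The last expression shows that $M_t^\Sigma$ is positive semidefinite.

A *face* of side $s$ is the set of $s^{d-1}$ edges leaving one side of a cube of side $s$. Put
$$a(r,t)=\mathbb E\|M_t^\Phi\|,$$
where $\Phi$ is a face of side $2r$ and the norm is the operator norm. By symmetry the choice of face is irrelevant.

**Lemma 2.** *For every scale $r$,*
$$\rho(r)^{1/2}\int_0^1t^{-1/2}a(r,t)^{1/2}\,dt\ge c .$$

*Proof.* Let $\Sigma$ be the boundary of the cube $\{-r+1,\dots,r\}^d$. Let $b=(3r,0,\dots,0)$ and $\tau=\sigma^0_0\sigma^0_b$.

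Changing the signs of the couplings in $\Sigma$ reverses the ground state inside the cube, and so changes the sign of $\tau$. Thus $\tau$ has mean zero given the other couplings, and $\mathbb E(T_1^\Sigma\tau)^2\le e^{-2}$. With $v_t=\nabla_\Sigma T_t^\Sigma\tau$, this gives
$$2\int_0^1\mathbb E|v_t|^2\,dt=1-\mathbb E(T_1^\Sigma\tau)^2\ge1-e^{-2}.\tag{8}$$

Let $\omega'$ be the part of $\omega$ on which $\tau$ changes and $u_\Sigma\ne0$. At such a crossing the torus splits into two connected sets, one containing $0$ and the other containing $b$. Each also contains an endpoint of an edge of $\Sigma$, so each has extent at least $r$. The smaller is a cluster containing $0$ or $b$. By translation invariance and Section 2.3, the function $R_t=T_t^\Sigma\omega'$ satisfies
$$\mathbb ER_t=\int\varphi\,d\omega'\le\rho(r).$$

Now fix $J$, and use (4) and (6) to write one factor of $v_t\cdot v_t$ as an integral against $\omega'$. The jump of $\tau$ has size 2. The Cauchy–Schwarz inequality and (7) give
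$$|v_t|^2\le2R_t^{1/2}\,(v_t\cdot M_t^\Sigma v_t)^{1/2},$$
so $|v_t|\le2(R_t\|M_t^\Sigma\|)^{1/2}$. Multiply by the bound $|v_t|\le(2t)^{-1/2}$ and take expectations:
$$\mathbb E|v_t|^2\le(2/t)^{1/2}\big(\rho(r)\,\mathbb E\|M_t^\Sigma\|\big)^{1/2}.\tag{9}$$

The norm of a positive semidefinite matrix is at most the sum of the norms of its diagonal blocks. Here $\Sigma$ consists of $2d$ faces, and the block of a face $\Phi$ is $T_t^{\Sigma\setminus\Phi}M_t^\Phi$. Jensen's inequality gives $\mathbb E\|M_t^\Sigma\|\le2d\,a(r,t)$. Inserting this in (9) and using (8) proves the lemma. ∎

### 3.3 The response cannot be strong at many scales

**Lemma 3.** *For $0<t\le1$ and every nonempty set $I$ of scales,*
$$\sum_{r\in I}\frac{t\,a(r,t)^2}{r^{d-1}}\le C\log(|I|+1).$$

*Proof.* Fix a face $\Phi^*$ of side $2\max I$ and subdivide it dyadically. For $e\in\Phi^*$, let $\Phi_s(e)$ be the dyadic face of side $s$ containing $e$. For $s<1$ let it be empty. Fix an integer $m\ge1$.

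For a dyadic face $\Phi$ of side $s=2r$, write $M_t^\Phi=D+O$. Here $D$ consists of the diagonal blocks belonging to the subfaces of side $s'=2^{-m}s$, and $D=0$ if $s'<1$.

If $w$ is a unit vector supported on one subface, then $|\sum_ew_e\sigma_e^0|\le(s')^{(d-1)/2}$. By (6) and (7), for every $J$,
$$\|D\|^2\le\frac Ct\,(2^{-m}s)^{d-1}.\tag{10}$$

We bound $O$ in Hilbert–Schmidt norm. Expand $\sigma_e^0=\sum_nc_e(n)H_n(J)$ in orthonormal Hermite polynomials. The index $n=(n_{e'})$ assigns a degree to each edge, and $\sum_nc_e(n)^2=1$. For $e,e'\in\Phi$,
$$\mathbb E\big[(M_t^\Phi)_{ee'}^2\big]=e^{2t}\sum_nc_e(n)^2\,n_{e'}\,e^{-2tn(\Phi)},$$
where $n(\Phi)$ is the total degree in $\Phi$.

All dyadic faces of side $s$ give the same value of $\mathbb E\|O\|_{\rm HS}^2$, so we may average over them. Writing $n_s=n(\Phi_s(e))$, we obtain
$$\frac{\mathbb E\|O\|^2_{\rm HS}}{s^{d-1}}\le\frac C{|\Phi^*|}\sum_{e\in\Phi^*}\sum_nc_e(n)^2\,(n_s-n_{s'})\,e^{-2tn_s}.\tag{11}$$

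For fixed $e$ and $n$, the sequence $n_s$ is nondecreasing, and
$$(n_s-n_{s'})\,e^{-2tn_s}\le\int_{n_{s'}}^{n_s}e^{-2ty}\,dy .$$
Each $y$ lies in at most $m$ of the intervals $[n_{s'},n_s)$. The sum of (11) over all scales is therefore at most $Cm/t$. Together with (10), this gives
$$\sum_{r\in I}\frac{t\,a(r,t)^2}{r^{d-1}}\le C\big(|I|\,2^{-m(d-1)}+m\big).$$
Choose $m=\lceil\log_2(|I|+1)\rceil$. ∎

*Proof of Theorem 1.* Put $g(r,t)=t\,a(r,t)^2/r^{d-1}$. Lemma 2 reads
$$\big(r^{d-1}\rho(r)^2\big)^{-1/4}\le C\int_0^1t^{-3/4}g(r,t)^{1/4}\,dt .$$
The weight $t^{-3/4}$ is integrable, so Jensen's inequality gives
$$\frac1{r^{d-1}\rho(r)^2}\le C\int_0^1t^{-3/4}g(r,t)\,dt .$$
Summing over $I$ and applying Lemma 3 proves (5).

The other two bounds follow from (3). For $p(r)$ we use $p(r)^{-2}\le4\rho(r)^{-2}+4$, and the fact that $r^{1-d}$ is summable over scales. ∎

## 4 Excitations on the scale of the system

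From now on $d=3$. Theorem 1 allows a few exceptional scales, and the system size could be one of them. For typical energies we can remove all exceptions.

**Theorem 2.** *For every integer $r$ with $2\le r\le L/32$,*
$$\mathbb E\Delta(r)\le\frac{Cr}{(\log r)^{1/15}},\qquad \mathbb P\left(\Delta(r)>\frac{2Ckr}{(\log r)^{1/15}}\right)\le2^{-k}\quad(k\ge1).$$

In particular, with probability tending to one there is a cluster of extent at least $\lfloor L/32\rfloor$ and energy $o(L)$.

*Proof.* The second bound follows from the first by Markov's inequality and (2). For bounded $r$, a row of spins proves the first. We therefore assume that $r$ is large.

*Choosing a size.* Apply (5) to the scales between $r^{1/4}$ and $r^{1/2}$. One of them, $s$, satisfies
$$s\rho(s)\ge G:=c\left(\frac{\log r}{\log\log r}\right)^{1/2}\ge1 .$$
If $\rho(r)\ge G/(2s)$, then (3) gives $\mathbb E\Delta(r)\le2\sqrt r$ and we are done.

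Otherwise, the clusters containing $0$ with $s\le\ell(A)<r$ have density at least $G/(2s)$. There is then a power of two $D\in[s,r)$ such that those with $D\le\ell(A)<2D$ have density at least $G/(4D)$.

*Choosing a shape.* Call a cluster a *bead* if $D\le\ell(A)<2D$ and its extent is attained along the first axis. By cubic symmetry, the beads containing $0$ have density at least $G/(12D)$.

A bead lifts to $\mathbb Z^3$. Call its lexicographically first and last sites its *entry* and *exit*. A bead has at most $8D^3$ sites, so by translation invariance the beads with a given entry have density at least $G/(96D^4)$.

Put $w=\lceil DG^{-1/7}\rceil\le D$. The possible displacements from entry to exit are covered by $C(D/w)^3$ cubes of side $w$. Hence there is a displacement $z$, with $D-1\le z_1<2D$, such that the beads with displacement within $w$ of $z$ carry a fraction at least $c(w/D)^3$ of this density. Distances here are in the sup norm.

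*Building a chain.* Let $n=\lceil r/D\rceil$. For $0\le i<n$, let $\mathcal B_i$ consist of these beads with entry within $w$ of
$$iz+\big((5i+3)w,\,0,\,0\big).$$
Then $\rho(\mathcal B_i)\ge cGw^6/D^7\ge c/w$. By Lemma 1, the cheapest member $B_i$ of $\mathcal B_i$ has mean energy at most $Cw$.

The first coordinates of sites in different beads differ by at least $2w$. No edge joins two beads, so their energies add.

Join $0$ to the first entry, and each exit to the next entry, by a path that corrects one coordinate at a time. Each path has at most $Cw$ sites and belongs to a deterministic list of at most $Cw^6$ paths. Adding it costs at most $2\sum|J_e|$, the sum being over the edges that touch it. The inequality $\mathbb E\max_iX_i\le\log\sum_i\mathbb Ee^{X_i}$ bounds the mean of this cost by $Cw$.

The union $Y$ of beads and paths is connected, contains $0$, and has extent at least $r$. It lies in the slab $0\le y_1\le14r$, which holds fewer than half of the sites. Its mean energy is at most
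$$Cnw\le Cr\,(G^{-1/7}+D^{-1})\le Cr(\log r)^{-1/15}.$$

Finally, add to $Y$ every component $H$ of its complement except the one containing the outside of the slab. Each addition lowers the energy by $E(H)\ge0$. The resulting set is a cluster. ∎

## 5 Topological properties

### 5.1 Handles

A *handle* of a set $A$ is a cube of side 7 containing a lattice loop in $A$ and a lattice loop in its complement with linking number $\pm1$. Let $h(A)$ be the largest number of disjoint handles. Clearly $h(A)\le|\partial A|$.

**Theorem 3.** *There are $\delta,c,C>0$ with the following property. For every $S_*\ge C\log L$, with probability at least $1-e^{-cS_*}$, every cluster with $|\partial A|\ge S_*$ and $E(A)\le\delta|\partial A|$ satisfies*
$$h(A)\ge c\,|\partial A| .$$

For large $L$ this covers all system-size clusters of energy $O(1)$, however they are sampled. It also covers the excitations of Theorems 1 and 2 when $r/\log L\to\infty$.

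The proof follows the strategy of the pattern theorems of Kesten and Madras [14]. We show that there are few cheap excitations, whereas one with few handles could be modified in exponentially many ways. A proportionality between genus and area was observed numerically for ferromagnetic interfaces in [15].

### 5.2 Counting cheap excitations

Call two edges *adjacent* if they have endpoints at sup-distance at most 1. Connectedness of edge sets will refer to this relation.

The boundary of a cluster is a union of at most four connected sets. To see this, split $\partial A$ into classes by joining edges that lie on a common plaquette. Each class meets every plaquette in an even number of edges, so it is a cocycle modulo 2. The first cohomology of the torus modulo 2 has dimension 3. With five or more classes, some proper nonempty union of them would therefore be a cut. That is impossible when $A$ and its complement are connected.

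Let $\mathcal S(S)$ be the family of all sets of sites whose boundary is contained in a union of four connected sets of at most $2S$ edges each.

**Lemma 4.** *For every $\eta>0$ there are $\delta>0$ and $S_0$ such that, for $S\ge S_0$,*
$$\sum_{A\in\mathcal S(S)}\mathbb P(E(A)\le\delta S)\le N^4e^{\eta S}.$$

*Proof.* Each of the four connected sets can be traversed by a walk of $4S$ steps, with pauses allowed. Record every $m$-th position, and let $F$ consist of the edges within distance $Cm$ of a recorded position. For $S\ge m$, the set $F$ contains $\partial A$ and has $V\le Cm^2S$ edges.

There are at most $(3N)^4(Cm^3)^{16S/m}$ possibilities for $F$. Fix $m$ so that this is at most $N^4e^{\eta S/2}$ for large $S$.

Now fix $F$. Given $J$, a set with $\partial A\subset F$ is determined up to complementation by the bond signs $s\in\{\pm1\}^F$ of the excited configuration. Fix $s$ and put $\lambda=\sqrt\delta\le1$. Let $J'=J+\lambda s$ on $F$ and $J'=J$ elsewhere.

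Suppose that a configuration $\sigma$ with signs $s$ on $F$ has excitation energy at most $\delta S$ for $J$. The ground state $\sigma'$ of $J'$ then satisfies
$$0\le J'\cdot(\sigma'-\sigma)\le\delta S-2\lambda\,\#\{e\in F:\sigma'_e\ne s_e\}.$$
So $s$ differs from $\sigma'$ on at most $\lambda S$ edges of $F$.

Choose an absolute constant $b$ with $\mathbb P(\sum_F|J_e|>bV)\le2^{-V}$. Outside this event, $\varphi(J)\le e^{(b+1)\lambda V}\varphi(J')$. Change variables from $J$ to $J'$ and then sum over $s$. The expected number of sets with $\partial A\subset F$ and $E(A)\le\delta S$ is at most
$$2+2e^{(b+1)\lambda V}\sum_{i\le\lambda S}\binom Vi .$$
Since $V\le Cm^2S$, this is at most $e^{\eta S/2}$ for small $\delta$ and large $S$. ∎

### 5.3 Finding room near the surface

Divide the torus into a grid of boxes with sides between $R$ and $2R$. For a box $B$, let $B^+$ be the set of sites within sup-distance $7R$ of it.

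- Boxes are *separated* if their sets $B^+$ are disjoint.
- $B$ is *tame* if $|J_e|\le M$ on all edges inside $B^+$.
- $B$ is *roomy* for $A$ if it contains an endpoint of an edge of $\partial A$, and also a site whose $\ell^1$-ball of radius 20 lies entirely in $A$ or entirely outside $A$.

**Lemma 5.** *There are $R,M,c_1,\delta_1>0$ such that the following holds for large $L$, outside an event of probability at most $CNe^{-cS}$. Every cluster of area $S$ and energy at most $\delta_1S$ has at least $c_1S$ separated boxes that are roomy and tame.*

*Proof.* Call a cube $K$ of side 41 *locked* if $|J_e|\le1$ on $\partial K$ and $J_e\ge|\partial K|+1$ inside $K$. If a configuration is not constant on a locked cube, making it constant there lowers its energy by at least 2. Hence the ground state is constant on every locked cube. Likewise, a configuration of excitation energy $E$ is nonconstant on at most $E/2$ members of any disjoint family of locked cubes.

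Call a box *good* if it is tame and contains a locked cube. By choosing first $R$ and then $M$ large, we make the probability $\epsilon_0$ of a bad box as small as we wish. Separated boxes are independent, and each $B^+$ meets at most $D_0$ such sets, where $D_0$ does not depend on $R$. For any $n$ given boxes, at least half are bad with probability at most $2^n\epsilon_0^{n/(2D_0)}$.

There are at most $NC^n$ connected sets of $n$ boxes, diagonal contacts included. Fix $\epsilon_0$ small. Except with probability $2Ne^{-n_0}$, every connected set of at least $n_0$ boxes is then at least half good.

A cluster of area $S$ has a connected piece of boundary with at least $S/4$ edges. The boxes containing their endpoints form a connected set of at least $n_0=S/(192R^3)$ boxes. All but at most $\delta_1S$ of the good boxes in this set are roomy. Take $\delta_1$ small and select a separated subfamily greedily. ∎

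### 5.4 Adding a handle at no cost

**Changing the set.** Let $B$ be roomy for $A$. All choices below are made by a fixed rule that depends only on $A$ and $B$.

Place the origin at the centre of the ball in the definition. Call its side of $\partial A$ white and the other side black. Let $y^*$ be a black site of smallest $\ell^1$-norm $k$, so that $21\le k\le6R+1$. Orient the axes so that $y^*$ has nonnegative coordinates.

Walk from $y^*$ to the origin, always lowering a largest coordinate by one. Let $U$ consist of this path without $y^*$, together with the ring of eight sites surrounding $(-1,-1,0)$ in the plane $y_3=0$. All sites of $U$ are white, and we recolour them black.

The ring is now linked with the white loop of eight sites surrounding $(-2,-1,0)$ in the plane $y_2=-1$. We have thus created a handle.

In the new colouring, let $P$ consist of $U$ and its black neighbours. Let $Q$ consist of the white sites that have norm less than $k$ or are neighbours of $U$. Clearly $P$ is connected. We check that $Q$ is connected too.

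- Let $y\in Q$ have norm at least 6 and lie off the axes. It has at least two neighbours of smaller norm, and at most one of them is in $U$.
- Let $y\in Q$ have norm at least 6 and lie on an axis. The path either runs along a half-axis or meets the axes only at norms at most 1. If the inward neighbour of $y$ were in $U$, then $y$ would lie on the path and be black.
- Every site of $Q$ is therefore joined within $Q$ to a site of norm at most 5. The half-ball $\{y_3<0,\ |y|_1\le20\}$ is connected and lies in $Q$. A site with $y_3=0$ steps down into it.
- From a site with $y_3>0$, consider the two rays that lower $y_1$ or $y_2$. At most one meets the path, because the path is totally ordered coordinatewise. Follow a free ray until that coordinate is at most $-3$, and then go down.

**Changing the couplings.** Let $\mathcal E$ be the set of edges with both ends in $P\cup Q$. It lies inside $B^+$ and includes every edge touching $U$. Suppose that $x\in\mathcal C$ and that $B$ is tame, and put $\xi=x(\partial A\cap\mathcal E)$.

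Set $M'=(2M+2)|\mathcal E|$. Call $x'$ *admissible* if it satisfies three conditions:

1. It equals $x$ outside $\mathcal E$.
2. On edges within $P$ or within $Q$, it lies in $[M',M'+1]$.
3. On the edges between $P$ and $Q$, its values sum to $\xi$, and all but a designated one lie in $[0,1]$.

We claim that every admissible $x'$ lies in $\mathcal C$. Let $Y$ be any set of sites. If $Y$ splits $P$ or $Q$, then by connectedness it cuts an edge of weight at least $M'$. Hence
$$x'(\partial Y\cap\mathcal E)\ge M'-(M+2)|\mathcal E|=M|\mathcal E|\ge x(\partial Y\cap\mathcal E),$$
and so $x'(\partial Y)\ge x(\partial Y)\ge0$.

Otherwise, let $\tilde Y$ be obtained from $Y$ by moving $U$ to the side containing $Q$. The two cuts agree outside $\mathcal E$. Inside $\mathcal E$, their weights under $x'$ and $x$ respectively are both $0$ or both $\xi$. Thus $x'(\partial Y)=x(\partial\tilde Y)\ge0$, which proves the claim.

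The same identity shows that the recoloured set has, under $x'$, exactly the energy that $A$ has under $x$.

**Comparing probabilities.** Let $\mathcal T$ be a family of $j$ separated boxes that are roomy for $A$. Let $A^{\mathcal T}$ be the set recoloured in all of them. Then, for every $t$,
$$\mathbb P\big(E(A)\le t,\ \text{all boxes of }\mathcal T\text{ are tame}\big)\le C^j\,\mathbb P\big(E(A^{\mathcal T})\le t\big).\tag{12}$$

Indeed, both probabilities are $2^{N-1}$ times Gaussian measures of subsets of $\mathcal C$. Project the first subset onto the unchanged coordinates and the sums $\xi_1,\dots,\xi_j$. Under the Gaussian measure these variables are independent, and each $\xi_i$ has density at most 1.

Above each point of the projection, the admissible couplings have Gaussian weight at least $c^j$ per unit volume in $(\xi_1,\dots,\xi_j)$. This holds because each box involves boundedly many couplings, all in bounded ranges. Applying the claim one box at a time shows that all these couplings lie in the second subset. This proves (12).

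### 5.5 Can a cheap cluster avoid handles?

*Proof of Theorem 3.* By enlarging $C$ we may assume that $L$ and $S_*$ are large. Fix an area $S\ge S_*$ and put $j=\lceil\varepsilon S\rceil$, with $\varepsilon$ to be chosen.

Let $X_S$ be the expected number of clusters of area $S$ that satisfy $E(A)\le\delta S$ and $h(A)<j$, and that have at least $c_1S$ separated, roomy and tame boxes. For each such cluster there are at least $(c_1/2\varepsilon)^j$ ways to choose $j$ of those boxes. By (12),
$$\Big(\frac{c_1}{2\varepsilon}\Big)^jX_S\le C^j\sum_{A,\mathcal T}\mathbb P\big(E(A^{\mathcal T})\le\delta S\big).\tag{13}$$
The sum runs over clusters of area $S$ with $h(A)<j$, and over families of $j$ separated roomy boxes.

Each recoloured set $U$ is connected, has bounded size, and touches $\partial A$. Hence $A^{\mathcal T}\in\mathcal S(S)$ when $\varepsilon$ is small, and $h(A^{\mathcal T})\le Cj$.

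A given set $A'$ occurs as $A^{\mathcal T}$ at most $C^j$ times. To see this, fix a maximal family of disjoint handles of $A'$. It has at most $Cj$ members, and every newly created handle meets one of them. Thus $\mathcal T$ is a subset of a list of at most $Cj$ boxes determined by $A'$. Given $\mathcal T$, there are at most $C^j$ choices for the recoloured sites, and these determine $A$.

None of these constants depends on $\varepsilon$ or $\delta$. Lemma 4 and (13) therefore give
$$X_S\le(C\varepsilon)^jN^4e^{\eta S}.$$
Choose $\varepsilon$ small enough that $C\varepsilon\le e^{-1}$. Then take $\eta=\varepsilon/2$, and choose $\delta\le\delta_1$ as in Lemma 4. This yields $X_S\le N^4e^{-\varepsilon S/2}$.

Add the exceptional probability from Lemma 5 and sum over $S\ge S_*$. For $S_*\ge C\log L$, the total is at most $e^{-cS_*}$. ∎

## 6 Conclusions

Large excitations of the Gaussian Edwards–Anderson model are strictly softer than the Fisher–Huse bound requires. Excitations of energy $O(1)$ are more frequent than that bound predicts, by any fixed factor, at all but boundedly many scales. In three dimensions, almost every sample has an excitation on the scale of the system whose energy is negligible compared with its length.

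Every large cheap excitation also has handles in proportion to its area. In terms of the link overlap $q_l=1-2|\partial A|/(3L^3)$, their number is of order $(1-q_l)L^3$. The small handles seen in [3] therefore survive any coarsening. They are present in every scenario, so their presence alone cannot favour the mean field picture.

Two questions raised by [3] remain open. One is whether $O(1)$ excitations reverse a finite fraction of the spins with probability bounded away from zero. The other is whether all such excitations wind around the lattice. By (2), a positive answer to the first would imply that these excitations occur, at bounded energy, in a fraction of the samples arbitrarily close to one.

## References

1. M. Mézard, G. Parisi and M. A. Virasoro, *Spin Glass Theory and Beyond*, World Scientific, 1987.
2. D. S. Fisher and D. A. Huse, Phys. Rev. B **38**, 386 (1988).
3. J. Houdayer, F. Krzakala and O. C. Martin, *Large-scale low-energy excitations in 3-d spin glasses*, cond-mat/0009382.
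4. F. Krzakala and O. C. Martin, Phys. Rev. Lett. **85**, 3013 (2000). See also M. Palassini and A. P. Young, Phys. Rev. Lett. **85**, 3017 (2000).
5. M. Shen, G. Ortiz, Y.-Y. Liu, M. Weigel and Z. Nussinov, *Universal fragility of spin-glass ground-states under single bond changes*, arXiv:2305.10376.
6. C. Chilin, E. Marinari, V. Martín-Mayor, G. Parisi, J. J. Ruiz-Lorenzo and D. Yllanes, *On the true low-energy excitations of the three-dimensional spin glass*, arXiv:2606.07197.
7. D. L. Stein, *Frustration and fluctuations in systems with quenched disorder*, arXiv:1406.0816.
8. P. Contucci, C. Giardinà and C. Giberti, *Interaction-flip identities in spin glasses*, arXiv:0811.2472.
9. S. Chatterjee, *Spin glass phase at zero temperature in the Edwards–Anderson model*, arXiv:2301.04112.
10. C. M. Newman and D. L. Stein, *Ground state excitations and energy fluctuations in short-range spin glasses*, arXiv:2510.27507; *Absence of σ-criticality in short-range spin glasses*, arXiv:2611.31584.
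11. J. Boursier and J.-C. Mourrat, *Free energy of non-convex multi-species Ising spin glasses with external fields*, arXiv:2610.18350.
12. A. Prékopa, Acta Sci. Math. (Szeged) **34**, 335 (1973).
13. M. Aizenman and J. Wehr, Commun. Math. Phys. **130**, 489 (1990).
14. H. Kesten, J. Math. Phys. **4**, 960 (1963); N. Madras, Ann. Comb. **3**, 357 (1999).
15. M. Caselle, F. Gliozzi and S. Vinti, *Condensation of handles in the interface of 3D Ising model*, hep-th/9304001.
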